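\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathcal{B}(H)}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Dilations for logmodular algebras]{Peak interpolation and dilations for logmodular algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every contractive Hilbert space representation of a Dirichlet algebra dilates to a $*$-representation. Whether this remains true for logmodular uniform algebras is a question going back to work of Foia\c{s} and Suciu in 1968. We show that it does. In particular, every contractive representation of $H^\infty$, weak*-continuous or not, is completely contractive. More generally, a contractive representation of a logmodular subalgebra of any unital $C^*$-algebra extends to a positive map, and logmodularity is needed only on a closed projection which supports the representation. The extension is obtained from an extremal problem, resembling Hay's noncommutative peak interpolation, by differentiating with respect to the majorant. As an application, Agler's dilation theorem is extended to all contractive representations of $H^\infty$ of an annulus.
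\end{abstract}

\maketitle

\section{Introduction}

Suppose that $A$ is a uniform algebra on a compact space $X$, and that $\rho$ is a contractive unital homomorphism from $A$ into the operators on a Hilbert space. One says that $\rho$ \emph{dilates} if it is the compression of a $*$-representation of $C(X)$. By a theorem of Arveson \cite{Arv69}, this happens exactly when $\rho$ is completely contractive. For the disc algebra it always happens, by Sz.-Nagy's theorem. The same is true for every \emph{Dirichlet} algebra, that is, whenever $\re A$ is dense in $C_{\mathbb R}(X)$, since $\re f\mapsto \re\rho(f)$ is then a densely defined positive linear map. The algebra $H^\infty$ of the disc is not Dirichlet. It does belong to Hoffman's class of \emph{logmodular} algebras \cite{Hof}, for which the functions $\log|f|$, with $f$ invertible in $A$, are dense in $C_{\mathbb R}(X)$. Most of the function theory of Dirichlet algebras carries over to this class. We refer to \cite{Gam} and \cite{Pau} for background.

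It has been a long-standing question whether the dilation theorem carries over too. Foia\c{s} and Suciu \cite{FS} obtained a dilation under an additional quadratic inequality, which holds if $\rho$ is $2$-contractive. Blecher and Labuschagne \cite{BLa} introduced logmodular subalgebras of general $C^*$-algebras, a class which includes Arveson's finite maximal subdiagonal algebras \cite{Arv67}. They showed that a completely contractive representation of such an algebra has only one completely positive extension. Paulsen and Raghupathi \cite{PR} returned to the question of existence, and proved that a $2$-contractive representation of a logmodular subalgebra extends to a positive map on the containing $C^*$-algebra. As far as we know, this is the best earlier result, and the question for contractive representations has remained open even for $H^\infty$. There the difficulty lies with the representations which are not weak*-continuous.

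We prove that \emph{every contractive representation of a logmodular uniform algebra dilates} (Theorem \ref{main}). This is deduced from a theorem about subalgebras of an arbitrary unital $C^*$-algebra $B$ (Theorem \ref{positive}), which improves on that of Paulsen and Raghupathi in two ways. The hypothesis of $2$-contractivity is removed, and the algebra need only be logmodular on a closed projection which supports the representation. The second improvement lets us treat algebras which are not logmodular. For example, every contractive representation of $H^\infty$ of an annulus dilates, which extends Agler's theorem \cite{Ag} for rational functions. When $B$ is noncommutative, we obtain, as in \cite{PR}, a positive extension. We do not prove that it is completely positive.

To handle the closed projection we use Hay's noncommutative peak interpolation \cite{Hay}. There a norm bound on an interpolating element $c$ is replaced by an operator inequality $c^*c\le p$, with a variable strictly positive majorant $p$, and this inequality is reduced to a norm estimate by dividing by $p^{1/2}$. We pose the same kind of problem for a representation: how large can $\rho(c)^*\rho(c)$ be if $c^*c\le p$? Under our hypotheses there is a best answer $F(p)$, and the proof of this uses only the norms of single elements of $A$. The map $F$ is not linear, but it preserves order and transforms correctly under the invertible elements of $A$. We take a limit of its difference quotients at $p=1$, and make the limit linear by averaging over translations. This last device comes from the nonlinear theory of Banach spaces \cite{Lin,BeL}.

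Section \ref{prelim} fixes notation, recalls Hay's interpolation theorem, and gives the averaging lemma. The extremal problem is solved in Section \ref{interp}. The main theorem is proved in Section \ref{reps}, together with a formula for the extension and a factorization theorem for matrices. In Section \ref{peak} we decompose representations along peak sets, and apply this to multiply connected domains.

\section{Representations, closed projections and preliminary results}\label{prelim}

In all that follows, $B$ is a unital $C^*$-algebra with selfadjoint part $B_{sa}$, and $A$ is a norm closed subalgebra containing the unit of $B$. We write $A^{-1}$ for the group of elements invertible in $A$. An element of $B$ is \emph{strictly positive} if it is positive and invertible. The algebra $A$ is \emph{logmodular} in $B$ if $\{a^*a : a\in A^{-1}\}$ is norm dense in the set of strictly positive elements. For $B=C(X)$ this is Hoffman's definition.

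A \emph{representation} of $A$ is a unital homomorphism $\rho:A\to\BH$. It \emph{dilates} if there is a unital $*$-representation $\pi$ of $B$, on a Hilbert space containing $H$, such that $\rho(a)=P_H\pi(a)|_H$ for $a\in A$. By the theorems of Arveson and Stinespring, three conditions are equivalent: $\rho$ dilates; $\rho$ is completely contractive; $\rho$ extends to a completely positive map on $B$. If $B$ is commutative, every positive map on $B$ is completely positive. These facts may be found in \cite{Pau}.

We identify $A^{**}$ with the weak*-closed subalgebra $A^{\perp\perp}$ of $B^{**}$. A contractive representation $\rho$ has a unique weak*-continuous linear extension
$$\tilde\rho:A^{\perp\perp}\to\BH .$$
This extension is contractive, and it is multiplicative because multiplication is separately weak*-continuous. If $q\in A^{\perp\perp}$ is a projection, then $\tilde\rho(q)$ is a contractive idempotent, hence an orthogonal projection. We say that $\rho$ is \emph{supported by} $q$ if $\tilde\rho(q)=I$.

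A projection in $B^{**}$ is \emph{closed} if it is the weak*-limit of a decreasing net of positive contractions in $B$. For $B=C(X)$ these are the characteristic functions $\chi_E$ of closed sets. We call a closed set $E$ a \emph{$p$-set} if $\chi_E\in A^{\perp\perp}$. If $f\in A$ equals $1$ on $E$ and $|f|<1$ elsewhere, then $E$ is a \emph{peak set}. In this case $f^k\to\chi_E$ weak*, so $E$ is a $p$-set. By Glicksberg's theorem, the $p$-sets of a uniform algebra are the intersections of peak sets \cite[II.12]{Gam}.

We use the following form of noncommutative peak interpolation.

\begin{theorem}[{\cite[Lemma 2.4 and Proposition 3.2]{Hay}}]\label{hay}
Let $q\in A^{\perp\perp}$ be a closed projection and let $p\in B$ be strictly positive. If $a_0\in A$ satisfies $a_0^*qa_0\le p$, then for each $\delta>0$ there is an $a\in A$ with $qa=qa_0$ and $a^*a\le p+\delta 1$.
\end{theorem}

The theorem also applies to the algebra of adjoints of elements of $A$. Thus if $b_0\in A$ and $b_0qb_0^*\le p$, there is a $b\in A$ with $bq=b_0q$ and $bb^*\le p+\delta 1$.

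The next lemma shows that an order preserving extension need not be linear to be useful. Its proof is the invariant mean argument for Lindenstrauss's theorem on linearizing Lipschitz projections (see \cite{Lin} and \cite[Chapter 7]{BeL}), with the observation that order is preserved.

\begin{lemma}\label{mean}
Let $\rho:A\to\BH$ be a representation. Suppose that a map $L:B_{sa}\to\BH_{sa}$, not assumed linear, satisfies
\begin{enumerate}
\item $L(x)\le L(y)$ whenever $x\le y$, and
\item $L(x+a+a^*)=L(x)+\rho(a)+\rho(a)^*$ for all $x\in B_{sa}$ and $a\in A$.
\end{enumerate}
Then $\rho$ extends to a positive linear map $\Psi:B\to\BH$.
\end{lemma}

\begin{proof}
Taking $a$ scalar in (2) gives $L(y+s1)=L(y)+sI$ for real $s$. Since $y-\|x\|1\le y+x\le y+\|x\|1$, it follows from (1) that
$$\|L(y+x)-L(y)\|\le\|x\|,\qquad x,y\in B_{sa}.$$
The additive group $B_{sa}$ is abelian, so there is a translation invariant mean $M$ on $\ell^\infty(B_{sa})$. For $x\in B_{sa}$ define a selfadjoint operator $\Psi(x)$ by
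$$\langle\Psi(x)\xi,\eta\rangle=M_y\,\big\langle (L(y+x)-L(y))\xi,\eta\big\rangle,\qquad \xi,\eta\in H,$$
where the subscript indicates the variable being averaged. Then $\|\Psi(x)\|\le\|x\|$. We have
$$L(y+x+x')-L(y)=\big(L(y+x'+x)-L(y+x')\big)+\big(L(y+x')-L(y)\big),$$
and so $\Psi(x+x')=\Psi(x)+\Psi(x')$ by the invariance of $M$. Being additive and continuous, $\Psi$ is real linear. It is positive by (1), and $\Psi(a+a^*)=\rho(a)+\rho(a)^*$ by (2). Extend $\Psi$ complex linearly to $B$. The last identity, applied to $a$ and to $ia$, gives $\Psi(a)=\rho(a)$.
\end{proof}

\section{Interpolation under a majorant}\label{interp}

We first give a local form of logmodularity, in which the inequalities are those appearing in the hypothesis of Theorem \ref{hay}.

\begin{definition}\label{local}
Let $q\in A^{\perp\perp}$ be a closed projection. We say that $A$ is \emph{logmodular on $q$} if, for every strictly positive $p\in B$ and every $\epsilon>0$, there are $a,b\in A$ such that
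$$a^*qa\le(1+\epsilon)p,\qquad bqb^*\le(1+\epsilon)p^{-1},\qquad qbaq=q.$$
\end{definition}

A logmodular algebra is logmodular on $q=1$. Indeed, we may choose $a\in A^{-1}$ with $(1+\epsilon)^{-1}p\le a^*a\le(1+\epsilon)p$, and then $b=a^{-1}$ satisfies $bb^*=(a^*a)^{-1}\le(1+\epsilon)p^{-1}$. If $B=C(X)$ and $E$ is a $p$-set, then $A$ is logmodular on $\chi_E$ precisely when the restriction algebra $A|_E$ is logmodular in $C(E)$. We then say that $A$ is \emph{logmodular on $E$}.

For the rest of this section we assume that $A$ is logmodular on a closed projection $q\in A^{\perp\perp}$, and that $\rho:A\to\BH$ is a contractive representation supported by $q$. Peak interpolation removes $q$ from the inequalities without changing the values of $\rho$. When $q=1$ this step is not needed.

\begin{proposition}\label{pairs}
For every strictly positive $p\in B$ and every $\epsilon>0$, there are $a,b\in A$ with
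\begin{equation}\label{pair}
a^*a\le(1+\epsilon)p,\qquad bb^*\le(1+\epsilon)p^{-1},\qquad \rho(b)\rho(a)=I.
\end{equation}
\end{proposition}

\begin{proof}
Let $a_0,b_0$ be given by Definition \ref{local} for $p$ and $\epsilon/2$. Choose $\delta>0$ such that $\delta1\le\frac{\epsilon}{2}p$ and $\delta1\le\frac{\epsilon}{2}p^{-1}$. By Theorem \ref{hay} and its adjoint form, there are $a,b\in A$ with $qa=qa_0$, $bq=b_0q$, and
$$a^*a\le(1+\tfrac{\epsilon}{2})p+\delta1,\qquad bb^*\le(1+\tfrac{\epsilon}{2})p^{-1}+\delta1 .$$
These imply the two inequalities in \eqref{pair}. Since $\tilde\rho(q)=I$, we have $\rho(a)=\tilde\rho(qa)=\rho(a_0)$, and in the same way $\rho(b)=\rho(b_0)$. Hence $\rho(b)\rho(a)=\tilde\rho(qb_0a_0q)=I$.
\end{proof}

For strictly positive $p\in B$, let $\mathcal S(p)$ be the norm closure of the set
$$\{\rho(c)^*\rho(c)\; :\; c\in A,\ c^*c\le p\}.$$
Its elements are positive operators of norm at most $\|p\|$. A set of positive operators seldom has a largest element, but this one does.

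\begin{proposition}\label{largest}
For every strictly positive $p\in B$ there is a unique operator $F(p)\in\mathcal S(p)$ such that $S\le F(p)$ for all $S\in\mathcal S(p)$.
\end{proposition}

\begin{proof}
Let $\epsilon_n=1/n$, and let $a_n,b_n$ satisfy \eqref{pair} with $\epsilon=\epsilon_n$. Then
$$S_n=(1+\epsilon_n)^{-1}\rho(a_n)^*\rho(a_n)$$
belongs to $\mathcal S(p)$. Suppose that $c\in A$ and $c^*c\le p$. Dividing by the majorants, we have $\|cp^{-1/2}\|\le1$ and $\|p^{1/2}b_n\|^2\le1+\epsilon_n$. The element $cb_n$ lies in $A$, and so
$$\|\rho(cb_n)\|^2\le\|cb_n\|^2\le1+\epsilon_n .$$
Since $\rho(c)=\rho(cb_n)\rho(a_n)$, it follows that
$$\rho(c)^*\rho(c)\le(1+\epsilon_n)\,\rho(a_n)^*\rho(a_n)=(1+\epsilon_n)^2S_n .$$
Passing to the closure, we obtain
\begin{equation}\label{compare}
S\le(1+\epsilon_n)^2S_n,\qquad S\in\mathcal S(p).
\end{equation}
In particular $S_m-S_n\le3\epsilon_n\|p\|I$ for all $m$ and $n$. Interchanging $m$ and $n$, we see that $(S_n)$ is a Cauchy sequence in norm. Its limit lies in $\mathcal S(p)$ and dominates every element of $\mathcal S(p)$, by \eqref{compare}. Uniqueness is clear.
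\end{proof}

\begin{lemma}\label{props}
Let $p$ and $p'$ be strictly positive elements of $B$.
\begin{enumerate}
\item If $p\le p'$, then $F(p)\le F(p')$.
\item If $g\in A^{-1}$, then $F(g^*pg)=\rho(g)^*F(p)\rho(g)$.
\item $F(sp)=sF(p)$ for every real $s>0$, and $F(1)=I$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p\le p'$ then $\mathcal S(p)\subset\mathcal S(p')$, which gives (1). The map $c\mapsto cg$ is a bijection of $A$, and $c^*c\le p$ if and only if $(cg)^*(cg)\le g^*pg$. As $\rho(g)$ is invertible, it follows that $\mathcal S(g^*pg)=\rho(g)^*\mathcal S(p)\rho(g)$. This proves (2), and the choice $g=s^{1/2}1$ gives the first part of (3). Finally, $\mathcal S(1)$ consists of positive contractions and contains $I$.
\end{proof}

{\bf Remark} \ Let $\rho$ be evaluation at the origin on $H^\infty\subset L^\infty(\mathbb T)$. The extremal $c$ is the outer function with $|c|^2=p$, and $F(p)=\exp\int\log p\;d\theta/2\pi$. So $F$ may be thought of as an operator valued geometric mean. In this example its derivative at $p=1$ is the arithmetic mean, which is the representing measure for $\rho$.

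\section{Contractive representations of logmodular algebras}\label{reps}

We now differentiate $F$. At this stage we do not know that a derivative exists, but by Lemma \ref{mean} a limit of difference quotients along an ultrafilter will do.

\begin{theorem}\label{positive}
Let $A$ be a closed unital subalgebra of a unital $C^*$-algebra $B$, and suppose that $A$ is logmodular on a closed projection $q\in A^{\perp\perp}$. Then every contractive representation $\rho:A\to\BH$ supported by $q$ extends to a positive linear map from $B$ to $\BH$. In particular, if $A$ is logmodular in $B$, then every contractive representation of $A$ has such an extension.
\end{theorem}

\begin{proof}
Let $F$ be as in Proposition \ref{largest}. For $x\in B_{sa}$ and $t>0$ with $t\|x\|<1$, put
$$L_t(x)=\frac{F(1+tx)-I}{t}.$$
By Lemma \ref{props}, $F(1+tx)$ lies between $(1-t\|x\|)I$ and $(1+t\|x\|)I$. Hence $\|L_t(x)\|\le\|x\|$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and define
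$$L(x)=\lim_{n\to\mathcal U}L_{1/n}(x)$$
in the weak operator topology. By Lemma \ref{props}(1), $L$ preserves order. It remains to check condition (2) of Lemma \ref{mean}.

Fix $x\in B_{sa}$ and $a\in A$. Below, $t>0$ is small, all error terms are measured in norm, and constants depend only on $\|x\|$ and $\|a\|$. Let
$$g_t=1+ta,\qquad p_t=1+t(x+a+a^*).$$
For small $t$ we have $g_t\in A^{-1}$ and $\frac12\le p_t\le2$. Also $g_t^*(1+tx)g_t=p_t+O(t^2)$. Thus there is a constant $C$ such that
$$(1-Ct^2)\,p_t\le g_t^*(1+tx)g_t\le(1+Ct^2)\,p_t .$$
Applying $F$ and using all three parts of Lemma \ref{props}, we get
$$(1-Ct^2)F(p_t)\le\rho(g_t)^*F(1+tx)\rho(g_t)\le(1+Ct^2)F(p_t).$$
Since $\|F(p_t)\|\le2$ and $\|L_t(x)\|\le\|x\|$, it follows that
\begin{align*}
F(p_t)&=\big(I+t\rho(a)^*\big)\big(I+tL_t(x)\big)\big(I+t\rho(a)\big)+O(t^2)\\
&=I+t\big(L_t(x)+\rho(a)+\rho(a)^*\big)+O(t^2).
\end{align*}
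In other words,
$$L_t(x+a+a^*)=L_t(x)+\rho(a)+\rho(a)^*+O(t).$$
Setting $t=1/n$ and taking the limit along $\mathcal U$ gives condition (2). Lemma \ref{mean} now provides the extension. The last assertion is the case $q=1$.
\end{proof}

Our main theorem follows at once.

\begin{theorem}\label{main}
Let $A$ be a logmodular subalgebra of $C(X)$. Then every contractive representation of $A$ is completely contractive, and dilates to a $*$-representation of $C(X)$. In particular, every contractive representation of $H^\infty$ dilates to a $*$-representation of $L^\infty(\mathbb T)$.

More generally, if a closed unital subalgebra $A$ of $C(X)$ is logmodular on a $p$-set $E$, then every contractive representation supported by $\chi_E$ dilates.
\end{theorem}

\begin{proof}
Theorem \ref{positive} gives a positive unital extension to $C(X)$. This is completely positive, because $C(X)$ is commutative, and Stinespring's theorem gives the dilation. The algebra $H^\infty$ is logmodular in $L^\infty(\mathbb T)$, since every strictly positive function is the squared modulus of an invertible outer function.
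\end{proof}

Once a completely positive extension is known to exist, the ultrafilter and the mean can be discarded. For logmodular algebras, the uniqueness statement below is due to Blecher and Labuschagne \cite{BLa}, and we adapt their use of the Schwarz inequality, which goes back to \cite{Hof}.

\begin{proposition}\label{formula}
In the situation of Theorem \ref{positive}, let $\Psi:B\to\BH$ be a completely positive extension of $\rho$. Then
\begin{equation}\label{means}
\Psi(p^{-1})^{-1}\le F(p)\le\Psi(p)
\end{equation}
for every strictly positive $p\in B$, and
$$\Psi(x)=\lim_{t\to0^+}\frac{F(1+tx)-I}{t}$$
in norm for every $x\in B_{sa}$. Hence $\Psi$ is unique, and its range lies in the $C^*$-algebra generated by $\rho(A)$.
\end{proposition}

\begin{proof}
If $c\in A$ and $c^*c\le p$, then $\rho(c)^*\rho(c)\le\Psi(c^*c)\le\Psi(p)$ by the Schwarz inequality. Thus $F(p)\le\Psi(p)$. Now let $a,b$ satisfy \eqref{pair}, and put $R=\Psi(p^{-1})$, which is invertible. The Schwarz inequality gives $\rho(b)\rho(b)^*\le(1+\epsilon)R$, that is, $\|R^{-1/2}\rho(b)\|^2\le1+\epsilon$. Therefore
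$$R^{-1}=\rho(a)^*\rho(b)^*R^{-1}\rho(b)\rho(a)\le(1+\epsilon)\rho(a)^*\rho(a)\le(1+\epsilon)^2F(p).$$
Letting $\epsilon\to0$ proves \eqref{means}. For $p=1+tx$, both outer terms of \eqref{means} equal $I+t\Psi(x)+O(t^2)$, and the remaining assertions follow.
\end{proof}

Theorem \ref{main} has a consequence which does not mention representations. Say that $f\in M_n(A)$ has a \emph{factorization of size $N$} if
$$f=C_0D_1C_1\cdots D_kC_k,\qquad k\le N,$$
where the $C_i$ are rectangular scalar matrices of norm at most $1$, and the $D_i$ are diagonal matrices of order at most $N$ with entries in the closed unit ball of $A$. A theorem of Blecher and Paulsen (\cite{BP}, see also \cite[Chapter 18]{Pau}) states that if all contractive representations of a unital operator algebra $A$ are completely contractive, then every $f\in M_n(A)$ with $\|f\|<1$ has a factorization of some size. Matrix factorizations over logmodular algebras were also studied in \cite{PR}.

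\begin{corollary}
For every $n\in\mathbb N$ and $0<r<1$ there is an integer $N=N(n,r)$ with the following property. If $A$ is any logmodular uniform algebra, then every $f\in M_n(A)$ with $\|f\|\le r$ has a factorization of size $N$.
\end{corollary}

\begin{proof}
Suppose not. For each $j$ choose a logmodular $A_j\subset C(X_j)$ and an $f_j\in M_n(A_j)$, of norm at most $r$, with no factorization of size $j$. Let $A$ and $B$ be the $\ell^\infty$-direct sums of the $A_j$ and of the $C(X_j)$. Given $p=(p_j)\in B$ with $p\ge\delta>0$, and given $0<\epsilon<\delta/2$, choose $a_j\in A_j^{-1}$ with $\||a_j|^2-p_j\|\le\epsilon$. Both $(a_j)$ and $(a_j^{-1})$ are bounded. Thus $A$ is logmodular in the commutative $C^*$-algebra $B$. By Theorem \ref{main} and the theorem of Blecher and Paulsen, $(f_j)\in M_n(A)$ has a factorization of some size $N$. Its $N$th coordinate is a factorization of $f_N$ of size $N$, a contradiction.
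\end{proof}

{\bf Remark} \ In Theorem \ref{main} it is not enough that $\log|A^{-1}|$ span a dense subspace of $C_{\mathbb R}(X)$. This weaker condition holds for the uniform closure of the rational functions with poles off $\overline\Omega$, on the boundary of a triply connected domain $\Omega$ bounded by disjoint analytic curves. Dritschel and McCullough \cite{DM} showed that this algebra has contractive representations which do not dilate.

\section{Peak sets}\label{peak}

We now use the local part of Theorem \ref{main} to go beyond logmodular algebras. In this section $B=C(X)$. Given a contractive representation $\rho:A\to\BH$ and a $p$-set $E$, write $Q_E=\tilde\rho(\chi_E)$. Since $A^{\perp\perp}$ is commutative, these orthogonal projections commute with each other and with $\rho(A)$.

\begin{proposition}\label{split}
Let $H_1$ be the closed span of the spaces $Q_EH$, where $E$ runs over the $p$-sets on which $A$ is logmodular. Then $H_1$ reduces $\rho$, and the restriction of $\rho$ to $H_1$ dilates.
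\end{proposition}

\begin{proof}
Each such $Q_EH$ reduces $\rho$, and the restriction of $\rho$ to it is supported by $\chi_E$. This restriction is completely contractive by Theorem \ref{main}. As the $Q_E$ commute, the span of finitely many of these spaces is an orthogonal sum of reducing subspaces, each contained in some $Q_EH$. So $\rho$ is completely contractive on every such span. These spans form an upward directed family whose union is dense in $H_1$.
\end{proof}

Recall that $E\subset X$ is a \emph{set of antisymmetry} for a uniform algebra $A$ if every function in $A$ which is real on $E$ is constant on $E$. Each such set is contained in a maximal one, and the maximal ones are $p$-sets \cite[II.13]{Gam}.

\begin{theorem}\label{antisym}
Let $A$ be a uniform algebra which is logmodular on each of its maximal sets of antisymmetry. Then every contractive representation of $A$ dilates.
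\end{theorem}

\begin{proof}
Let $\rho$ be a contractive representation. The norm of a matrix over $C^*(\rho(A))$ is the supremum of its norms in the irreducible representations of this $C^*$-algebra. Composing $\rho$ with these, we may assume that $\rho$ has no nontrivial reducing subspace. Then every $Q_E$ is $0$ or $I$.

Let $\mathcal F$ be the family of $p$-sets $E$ with $Q_E=I$, and let $E_0$ be its intersection. The family contains $X$ and is closed under finite intersections. By the regularity of measures, the decreasing net $(\chi_E)_{E\in\mathcal F}$ converges weak* to $\chi_{E_0}$. Hence $E_0\in\mathcal F$.

Suppose that $f\in A$ is real on $E_0$. For $s\in\mathbb R$ let
$$E_+=\{x\in E_0:f(x)\ge s\},\qquad E_-=\{x\in E_0:f(x)\le s\}.$$
The weak*-closed algebra $A^{\perp\perp}$ contains the selfadjoint element $f\chi_{E_0}$, and hence its spectral projections. So $E_+$ and $E_-$ are $p$-sets. Their union is $E_0$, so $Q_{E_+}$ and $Q_{E_-}$ are not both zero. Thus one of the two sets belongs to $\mathcal F$, and therefore equals $E_0$. As $s$ was arbitrary, $f$ is constant on $E_0$.

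It follows that $E_0$ lies in a maximal set of antisymmetry $E$. Then $Q_E=I$, and Theorem \ref{main} applies.
\end{proof}

For example, the theorem applies to $C([0,1],H^\infty)$, whose restrictions to its maximal sets of antisymmetry are copies of $H^\infty$. This algebra is not logmodular. Indeed, let $u\in L^\infty(\mathbb T)$ be real, and suppose that $a$ is invertible with $\|\log|a(t)|-tu\|<\epsilon$ for all $t$. Then $a(1)/a(0)$ is connected to $1$ in $(H^\infty)^{-1}$, so it has a logarithm in $H^\infty$. Hence $u$ is within $2\epsilon$ of $\re H^\infty$. This cannot hold for all $u$ and $\epsilon$, as $H^\infty$ is not Dirichlet.

\bigskip

Now let $\Omega$ be a bounded plane domain whose boundary consists of $d+1$ disjoint analytic Jordan curves, and let $m$ be harmonic measure for a point of $\Omega$. By taking nontangential limits we regard $A=H^\infty(\Omega)$ as a weak*-closed subalgebra of $L^\infty(m)=C(X)$.

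We need some standard facts, for which see \cite[Chapter 4]{Fis}. A nonzero function in $A$ is nonzero almost everywhere. For real $u\in L^1(m)$, the Poisson integral $P[u]$ has nontangential limits $u$ almost everywhere. It is the real part of a holomorphic function on $\Omega$ if and only if the vector $\lambda(u)\in\mathbb R^d$ of periods of its conjugate is zero. The linear map $\lambda$ is continuous on $L^1_{\mathbb R}(m)$ and vanishes on constants. It maps $L^\infty_{\mathbb R}(m)$ onto $\mathbb R^d$, as one sees from the functions $\log|z-z_j|$, with one point $z_j$ in each hole.

A bounded functional $\nu$ on $L^\infty(m)$ is \emph{singular} if there are sets $G$ of arbitrarily small measure such that $\nu(x)=\nu(\chi_Gx)$ for all $x$. By the theorem of Yosida and Hewitt \cite{YH}, every bounded functional is the sum of a weak*-continuous functional and a singular one.

The construction of the peak function in the next lemma is that of Amar and Lederer \cite{AL} and Ando \cite{An}. The further point is that periods do not obstruct logmodularity on the resulting peak set.

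\begin{lemma}\label{null}
Let $\nu$ be a singular functional on $L^\infty(m)$. There is an $f\in H^\infty(\Omega)$ with $\|2f-1\|\le1$ such that
\begin{enumerate}
\item $|f|<1$ almost everywhere,
\item $\nu(fx)=\nu(x)$ for all $x\in L^\infty(m)$, and
\item $H^\infty(\Omega)$ is logmodular on the peak set $E\subset X$ where $f=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose sets $G_k$ with $m(G_k)\le2^{-k}$ and $\nu=\nu(\chi_{G_k}\,\cdot)$, and let $u_0=\sum_k\chi_{G_k}\in L^1(m)$. Choose a bounded real $v_0$ with $\lambda(u_0+v_0)=0$. After adding a constant we may assume that $v_0\ge0$. Let $h$ be holomorphic with $\re h=P[u_0+v_0]\ge0$, and put
$$g=\frac1{1+h},\qquad f=1-g .$$
Then $2f-1=(h-1)/(h+1)$ has norm at most $1$. Consequently $|f|<1$ wherever $f\ne1$, so $E$ is a peak set. Since $g\neq0$ almost everywhere, (1) holds.

We have $|g|\le(1+u_0)^{-1}$ almost everywhere. Thus, for every $x$ and $k$,
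$$|\nu(gx)|=|\nu(\chi_{G_1}\cdots\chi_{G_k}gx)|\le\frac{\|\nu\|\,\|x\|}{k+1}.$$
So $\nu(gx)=0$, which is (2).

For (3), let $Y_k\subset\partial\Omega$ be the set where $|g|\ge1/k$. These sets increase to a set of full measure. Hence the subspaces $\lambda(\chi_{Y_k}L^\infty_{\mathbb R}(m))$ increase and have dense union in $\mathbb R^d$, so one of them is all of $\mathbb R^d$. Fix such a $k$. Since $\chi_{Y_k}\le k|g|$, the function $\chi_{Y_k}$, viewed in $C(X)$, vanishes on $E$.

Given a strictly positive $p\in L^\infty(m)$, choose $v\in\chi_{Y_k}L^\infty_{\mathbb R}(m)$ such that $u=\frac12\log p+v$ satisfies $\lambda(u)=0$. Let $h_1$ be holomorphic with $\re h_1=P[u]$. Then $a=e^{h_1}$ and $b=e^{-h_1}$ belong to $H^\infty(\Omega)$, and $ba=1$. Also $|a|^2=pe^{2v}$, which equals $p$ on $E$. This proves (3).
\end{proof}

\begin{theorem}\label{domains}
Every contractive representation of $H^\infty(\Omega)$ is the orthogonal direct sum of a weak*-continuous representation and a representation which dilates. If $\Omega$ is an annulus, then every contractive representation of $H^\infty(\Omega)$ dilates.
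\end{theorem}

\begin{proof}
Let $\rho$ be a contractive representation, let $H_1$ be as in Proposition \ref{split}, and let $\rho_0$ be the restriction of $\rho$ to $H_0=H\ominus H_1$. For the first assertion we must show that $\rho_0$ is weak*-continuous.

Fix $\xi,\eta\in H_0$. Extend the functional $a\mapsto\langle\rho(a)\xi,\eta\rangle$ to $L^\infty(m)$ by the Hahn--Banach theorem, and write the extension as $\mu+\nu$, with $\mu$ weak*-continuous and $\nu$ singular. Let $f$ and $E$ be given by Lemma \ref{null} for $\nu$. By part (3) of that lemma, $Q_E\xi=0$. Since $f^k\to\chi_E$ weak* in $A^{\perp\perp}$, we have for every $a\in A$ that
$$0=\langle\rho(a)Q_E\xi,\eta\rangle=\lim_k\,\langle\rho(af^k)\xi,\eta\rangle=\lim_k\big(\mu(af^k)+\nu(af^k)\big)=\nu(a).$$
In the last step, $\mu(af^k)\to0$ by part (1) and dominated convergence, while $\nu(af^k)=\nu(a)$ by part (2). So $\langle\rho(\cdot)\xi,\eta\rangle=\mu|_A$ is weak*-continuous. The vector functionals span a norm dense subspace of the predual of $\mathcal B(H_0)$, and hence $\rho_0$ is weak*-continuous.

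Now let $\Omega=\{z:r<|z|<1\}$ with $0<r<1$. Agler's theorem \cite{Ag} states that every contractive representation of the rational functions with poles off $\overline\Omega$, with the supremum norm, is completely contractive. Let $a\in M_n(H^\infty(\Omega))$. The Fej\'er means $a_k$ of its Laurent series are matrices of Laurent polynomials. They are averages of rotations of $a$, so $\|a_k\|\le\|a\|$, and they converge weak* to $a$ on both boundary circles. Applying $\rho_0$ entrywise, we obtain
$$\|\rho_0(a)\|\le\liminf_k\|\rho_0(a_k)\|\le\|a\|.$$
Thus $\rho_0$ is completely contractive, and so is $\rho$.
\end{proof}

So on a domain of higher connectivity, where dilation can fail, the failure always occurs in the weak*-continuous summand.

We have left open the noncommutative form of the question in \cite{PR}, namely whether every contractive representation of a logmodular subalgebra of a noncommutative $C^*$-algebra is completely contractive. Theorem \ref{positive} provides a positive extension. By Proposition \ref{formula}, if there is any completely positive extension, then it is the one constructed in that theorem. What remains is therefore to decide whether this particular map is always completely positive.

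\end{document}
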